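# Zero modes of Dirac operators with magnetic links and the detection of knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when the knotting of a magnetic field line forces the Dirac operator on $\mathbb S^3$ to have a zero mode. For an ordinary Aharonov–Bohm flux it never does: every knot type contains a curve for which the kernel is trivial at every value of the flux. For fluxes with gauge group $U(2)$ it always does. More generally, a link is non-trivial if and only if each of its positions carries a $U(2)$ flux with a zero mode.

## 1. Introduction

The kernel of a three-dimensional Dirac operator is not controlled by an index, and it depends delicately on the shape of the magnetic field. In this paper we ask whether the topology of the field lines can nevertheless force it to be non-trivial. The natural setting is that of a field concentrated on a link. For knots we answer the question for every gauge group $U(n)$.

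### 1.1. Overview

In two dimensions, the Aharonov–Casher theorem [AC] counts zero modes in terms of the total flux. In three dimensions they were discovered by Loss and Yau [LY], in connection with the collapse of atoms in magnetic fields [FLL]. They are exceptional [BE], and the sharp lower bound on the size of a field supporting one has recently been found [FL, WZ]. Much less is known about the role of the field lines. They are linked in the examples of Erdős and Solovej [ES], whereas certain fields with unlinked field lines have no zero modes [El].

Portmann, Sok and Solovej [PSS1] constructed Dirac operators whose field is supported on a link, and proved that a round circle has no zero modes. In [PSS2] they computed the spectral flow as the flux on an unknot runs through a period, and in [PSS3] they approximated their operators by smooth ones. An unknot with large writhe has zero modes, so only a property shared by all positions of a knot can reflect its type. Sok and Solovej [SS] showed that the spectral flow at writhe zero vanishes for iterated torus knots, and conjectured this for all knots. A vanishing spectral flow does not exclude zero modes, and these works leave open whether knottedness forces them.

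### 1.2. Main results

Links are smooth and oriented. A flux with gauge group $U(n)$ on a link $\gamma$ is a flat Hermitian bundle $E$ of rank $n$ over $\mathbb S^3\setminus\gamma$. It determines a self-adjoint Dirac operator $\mathcal D_E$ (Section 2). For $n=1$ this is the operator $\mathcal D_{\boldsymbol A}^{(-)}$ of [PSS1]. The other extensions considered there correspond to reversing components of $\gamma$.

**Theorem 1.** *Every knot type contains a curve such that $\ker\mathcal D_E=\{0\}$ for every flux of rank one. The writhe of this curve can be taken arbitrarily small.*

No eigenvalue crosses zero for such a curve, so this contains the conjecture of [SS]. In rank two the answer is the opposite.

**Theorem 2.**

1. *Let $\gamma$ be any link that is not isotopic to an unlink. For some orientation of $\gamma$ there is a flux $E$ of rank two with $\ker\mathcal D_E\neq\{0\}$. If all linking numbers vanish, in particular if $\gamma$ is a knot, every orientation works.*
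2. *Every unlink has a position in which $\ker\mathcal D_E=\{0\}$ for all orientations and all fluxes of all ranks.*

The difference arises because the longitude of a non-trivial knot is trivial in homology but not in the knot group. A non-abelian flux can therefore pass through the knot that carries it. The following bound, of Aharonov–Casher type, turns this into zero modes. We write $E_t$ for $E$ with an additional ordinary flux $2\pi t$ on the component $\gamma_1$.

**Theorem 3.** *Suppose that $\gamma_1$ has linking number zero with the other components of $\gamma$. There is a number $\beta_*\in\frac12(1-\operatorname{Wr}\gamma_1)+\mathbb Z$ with the following property. If the holonomy of $E$ along the Seifert longitude of $\gamma_1$ has eigenvalues $e^{-2\pi i\beta_j}$ with $\beta_*<\beta_j<\beta_*+1$, then*
$$\sum_{0\le t<1}\dim\ker\mathcal D_{E_t}\ \ge\ |\beta_1+\dots+\beta_n| .$$

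Theorem 1 is proved in Section 3 by gluing mirror-symmetric pieces, and Theorem 3 in Section 4. Theorem 2 is proved in Section 5. It relies on the non-vanishing theorem of Kronheimer and Mrowka for instanton homology. We do not classify the links with several components that force zero modes in rank one.

**Notation.** Clifford multiplication $\sigma$ is given by the Pauli matrices in a positive frame, and $D=-i\sigma(\nabla)$. Inner products are antilinear in the first entry. The meridian and the Seifert longitude of $\gamma_k$ are $\mu_k$ and $\lambda_k$.

## 2. The Dirac operator for a non-abelian magnetic link

### 2.1. Definition

Extend the unit tangent $T$ of $\gamma$ smoothly to a unit vector field near $\gamma$, and put $\psi_\uparrow=\frac12(1+\sigma(T))\psi$. All derivatives are taken in the complement of $\gamma$.

An $E$-valued spinor is *admissible* if $\psi$ and $D\psi$ are locally square integrable up to $\gamma$, and the same holds for $\nabla\psi_\uparrow$ near $\gamma$. Interior estimates give $\operatorname{dist}(\cdot,\gamma)\nabla\psi\in L^2_{\rm loc}$, so the extension of $T$ is irrelevant. A *solution* is an admissible spinor with $D\psi=0$. The operator $\mathcal D_E$ is $D$ acting on the admissible spinors on $\mathbb S^3$.

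Solutions are conformally covariant. We therefore take $\gamma\subset\mathbb R^3$ and use a radial conformal metric on $\mathbb S^3=\mathbb R^3\cup\{\infty\}$ that is Euclidean on a large ball. We often use unique continuation: on a connected set, a solution that vanishes on a piece of a surface vanishes identically [BW].

### 2.2. Coordinates and self-adjointness

Consider a component of length $\ell$. Choose a positive frame $(n_1,n_2,T)$, homotopic to the Seifert framing, with constant twist $\tau=n_1'\cdot n_2$. By Călugăreanu's formula, $\tau\ell=-2\pi\operatorname{Wr}$. On a thin tube $N=\{r\le r_0\}$ use the coordinates
$$x=\gamma(s)+r(\cos\theta\,n_1+\sin\theta\,n_2),\qquad \varphi=2\pi s/\ell .$$
The volume density is $h=1-T'(s)\cdot(x-\gamma(s))$, and we assume $|h-1|\le\frac14$.

Since $\pi_1(N\setminus\gamma)$ is abelian, $E$ splits there into line bundles $\mathcal L_p$, $p=(\alpha,\beta)\in\mathbb R^2$, with connection $\mathrm d+i\alpha\,\mathrm d\theta+i\beta\,\mathrm d\varphi$. Integer shifts of $p$ are gauge transformations.

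The lift of our frame to spinors changes sign along the knot, because a Seifert surface has odd Euler characteristic. We multiply it by $e^{i\varphi/2}$. In the resulting trivialization, with $\psi=(u,v)$, a computation gives
$$hD=\sigma_3Q+h^{1/2}D_\perp h^{1/2},\qquad D_\perp=\begin{pmatrix}0&d^*\\ d&0\end{pmatrix},\tag{2.1}$$
where
$$Q=-i\partial_s+\tfrac{2\pi}{\ell}\big(\beta+\tfrac12\big)-\tau\big(-i\partial_\theta+\alpha+\tfrac12\sigma_3\big),$$
$$d=-ie^{i\theta}\Big(\partial_r+\frac{i\partial_\theta-\alpha}r\Big),\qquad d^*=-ie^{-i\theta}\Big(\partial_r+\frac{-i\partial_\theta+\alpha}r\Big).$$

We regard these as operators on $(\mathbb R/\ell\mathbb Z)\times\mathbb R^2$. Here $d$ is closed from smooth functions vanishing near $r=0$. Its domain is $\{u:\nabla_\perp u\in L^2\}$, by Hardy's inequality if $\alpha\notin\mathbb Z$ and because points have zero capacity otherwise. We have $\|du\|=\|\nabla_\perp u\|$, and the adjoint $d^*$ has the maximal domain.

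**Proposition 4.** *A spinor supported in the interior of $N$ is admissible if and only if it lies in $\operatorname{dom}Q\cap\operatorname{dom}D_\perp$. In that case*
$$\|Q\psi\|+\|D_\perp\psi\|\le C(\|D\psi\|+\|\psi\|),\tag{2.2}$$
*with $C$ independent of $p$. The operator $\mathcal D_E$ is self-adjoint. It is unchanged if a component with trivial meridian holonomy is deleted.*

*Proof.* The operator $Q$ has pure point spectrum and commutes with $\sigma_3$ and $D_\perp$, which anticommute. Hence $\sigma_3Q+D_\perp$ is self-adjoint on the stated domain, and
$$\|(\sigma_3Q+D_\perp)\psi\|^2=\|Q\psi\|^2+\|D_\perp\psi\|^2 .$$
Extend $h$ with bounded gradient and $|h-1|\le\frac12$. Then (2.1) differs from this operator by $(h-1)D_\perp$ plus a bounded term. The Kato–Rellich theorem gives self-adjointness on the same domain, together with (2.2).

Elements of this domain are admissible. Conversely, if $(u,v)$ is admissible, then $(u,0)$ lies in the domain, so $D(0,v)\in L^2$. The two components of (2.1) then give $d^*v\in L^2$ and $Qv\in L^2$.

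A partition of unity now shows that $\mathcal D_E$ is self-adjoint. For $\alpha=0$ both $d$ and $d^*$ have domain $H^1$ in the transverse variables, which gives the last claim. ∎

### 2.3. Compactness

The next lemma is a local form of the compactness theorem of [PSS1] and of the effective operator of [PSS2]. A proof is given in the Appendix. Put
$$q_p=-i\partial_s+\tfrac{2\pi}\ell\big(\beta+\tfrac12\big)-\tau\big(\alpha-\tfrac12\big).$$

**Lemma 5.** *Let $p_n\to p$ with $0<\alpha\le1$. Let $\psi_n$ be admissible for $\mathcal L_{p_n}$ and supported in the interior of $N$, with $\|\psi_n\|+\|D\psi_n\|$ bounded.*

*(a) Weak limits of $\psi_n$ are admissible for $\mathcal L_p$.*

*(b) If $\alpha<1$, or if all $\alpha_n\ge1$, then $(\psi_n)$ is precompact in $L^2$.*

*(c) Suppose $\varepsilon_n=1-\alpha_n\to0^+$. Let $\chi(r)$ be a cutoff equal to $1$ near $0$. Then*
$$\psi_n=(0,c_n(s)e_n(r))+\phi_n,\qquad e_n=\sqrt{\varepsilon_n/\pi}\;\chi(r)\,r^{-\alpha_n},$$
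*where $c_n$ is bounded in $L^2$, $(\phi_n)$ is precompact, and $\int_{r<\varrho}|\phi_n|^2\le C\varrho$. If $D\psi_n=0$ for $r\in\operatorname{supp}\chi$ and $s$ in an open set $I$, then $q_{p_n}c_n\to0$ in $H^{-1}(I)$.*

By (b), $\mathcal D_E$ has compact resolvent. We call $p$ *critical* if
$$\alpha\in\mathbb Z\quad\text{and}\quad\beta\in\tfrac12(1-\operatorname{Wr})+\mathbb Z .$$
For $\alpha=1$ this means precisely that $q_p$ is not invertible.

In the gauge with parameter $-\varepsilon_n$, the first term in (c) reads $(0,c_ne^{i\theta}e_n)$. We call $c_n$ the *amplitude*. An amplitude is *parallel* if $q_{(1,0)}c=0$. Equivalently, it is constant when computed with a parallel normal frame and its lift to spinors. Parallel transport once around the knot multiplies amplitudes by
$$-e^{-i\pi\operatorname{Wr}} .\tag{2.3}$$

### 2.4. Mirror-symmetric links

The following is a variant of the invertible double construction [BW]. Let $\iota$ be the reflection in a plane $\Pi$, which we take to be $\{x_3=0\}$. Consider a curve system in an $\iota$-invariant open set, with a flat bundle on its complement. We call it *mirror symmetric* if $\iota$ maps the curves to themselves with reversed orientation, and lifts to the flat bundle as the identity over $\Pi$. The curves then meet $\Pi$ orthogonally.

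**Lemma 6.** *In a mirror-symmetric configuration, the involution $R\psi=\sigma_3\,\psi\circ\iota$ preserves solutions. If $\psi$ is a solution with $R\psi=\pm\psi$, then for every compactly supported smooth $\chi\ge0$,*
$$\int_\Pi\chi|\psi|^2\le\int|\nabla\chi|\,|\psi|^2 .\tag{2.4}$$
*In particular, a mirror-symmetric magnetic link in $\mathbb S^3$ has no zero modes.*

*Proof.* We have $DR=-RD$. The tangent $T'$ at a reflected point satisfies $\sigma(T')=\sigma_3\sigma(T)\sigma_3$, so $R$ preserves admissibility.

By the symmetry of $D$, $\int\langle\psi,\sigma(\mathrm df)\psi\rangle=0$ for every real Lipschitz $f$ of compact support. Take $f=\chi\min(1,y_+/\eta)$, where $y$ is a defining function of $\Pi$ that equals $\pm s$ near the points where the curves cross $\Pi$. Since $Q\psi\in L^2_{\rm loc}$, the restriction of $\psi$ to the normal discs is $L^2$-continuous in $s$. We may therefore let $\eta\to0$. As $\sigma_3\psi=\pm\psi$ on $\Pi$, this gives (2.4).

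For the last claim take $\chi=1$ and use unique continuation. ∎

## 3. Non-existence of zero modes for ordinary fluxes

We prove Theorem 1 by joining three mirror-symmetric pieces along long conformal necks. Gluing along necks is a familiar device for Dirac operators (see e.g. [Bä]). The difficulty here is that the pieces do not decouple as the flux tends to $2\pi$.

### 3.1. Cones and caps

Fix a diagram of the knot in which changing $m$ crossings gives the unknot, and put $k=4m$. Choose a plane $\Pi_0$ through the origin and $k$ points of $\mathbb S^2\setminus\Pi_0$, placed symmetrically with respect to $\Pi_0$.

For small $\delta>0$, split the $j$th point into two nearby points $z_j^\pm$ at Euclidean distance $\delta$. Do this so that the reflection exchanges the sets $\{z_j^+\}$ and $\{z_j^-\}$. The *cone* $C$ consists of the outgoing rays through the $z_j^+$ and the incoming rays through the $z_j^-$.

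A *cap* is a system of $k$ disjoint arcs in $\mathbb R^3\setminus\Pi_0$ that is mirror symmetric in $\Pi_0$ and agrees with $C$ for $|x|\ge1$. Its $j$th arc enters along $z_j^-$ and leaves along $z_j^+$.

Put $t=\log|x|$. Let $z$ be a stereographic coordinate on $\mathbb S^2$ in which the reflection is $z\mapsto\bar z$ and $(\operatorname{Re}z,\operatorname{Im}z,t)$ is positively oriented. Then $\mathbb R^3\setminus\{0\}$ is conformal to the cylinder with metric $\mathrm dt^2+\Omega^2|\mathrm dz|^2$, where $\Omega=2/(1+|z|^2)$.

For the flux $2\pi(1-\varepsilon)$ on $C$ we use the connection
$$\mathrm d-i\varepsilon\,\mathrm d\arg F,\qquad F=\prod_j\frac{z-z_j^+}{z-z_j^-} .$$
Writing $\psi=\Omega^{-1/2}(u,v)$, the Dirac equation on the cylinder becomes
$$\Omega\,\partial_tu=-2|F|^{\varepsilon}\partial_z\big(|F|^{-\varepsilon}v\big),\qquad \Omega\,\partial_tv=2|F|^{-\varepsilon}\partial_{\bar z}\big(|F|^{\varepsilon}u\big).\tag{3.1}$$
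We write the singular terms of $v$ at $z_j^+$ and of $u$ at $z_j^-$ as
$$\sqrt{\frac{\varepsilon}{\pi\Omega(z_j^+)}}\;\frac{c_j^+(t)\,|F|^{\varepsilon}}{\overline{z-z_j^+}}\qquad\text{and}\qquad\sqrt{\frac{\varepsilon}{\pi\Omega(z_j^-)}}\;\frac{c_j^-(t)\,|F|^{-\varepsilon}}{z-z_j^-}.\tag{3.2}$$
After a dilation to $|x|\approx1$, the $c_j^\pm$ are the amplitudes of Section 2.3, up to a fixed phase for each ray and a factor tending to $1$ as $\varepsilon\to0$. Set
$$M_{jl}=\frac{2}{\sqrt{\Omega(z_j^+)\Omega(z_l^-)}\;(z_j^+-z_l^-)} .$$
Then $M_{jj}=2\zeta_j/\delta$ with $|\zeta_j|=1$, while the off-diagonal entries stay bounded as $\delta\to0$.

A cap is *tuned* if parallel transport along its $j$th arc is given by $c_j^+=\zeta_jc_j^-$, for every $j$.

Every cap can be tuned by an isotopy. Inserting small helical coils changes the transport along an arc by any desired phase, as in (2.3). We do this on one side of $\Pi_0$ and reflect. In the present frame the reflection acts by $\sigma_2$. It sends $(c_j^+,c_j^-)$ to $(ic_j^-,-ic_j^+)$ on the mirror arc $j'$, and $\zeta_{j'}=-\bar\zeta_j$. So the mirror arcs are tuned too.

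### 3.2. Construction of the curve

Represent the knot by an arc in the upper half-space that ends vertically on $\Pi=\{x_3=0\}$. Add $m$ kinks to its diagram, with signs opposite to those of the $m$ chosen crossings. Changing all these $2m$ crossings unknots the arc.

Enclose each of them in a small ball. Join the first $m$ balls into one by tubes avoiding the arc, and do the same for the kinks. The two resulting tangles are mirror images with reversed orientation, both before and after the changes.

Join these two balls as well, and identify them with the two halves of the unit ball, sending the endpoints of the $j$th strand to $z_j^\mp$. Any two orientation-preserving embeddings of a ball are isotopic. So after an isotopy our ball is a round unit ball with centre $x_0$, and near its boundary the arc agrees with $x_0+C$.

We have obtained two caps $B_0$ and $B_1$, which we tune. Inserting $B_1$ in the ball gives the knotted arc, and inserting $B_0$ gives an unknotted one.

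For $L>0$ define a closed curve $\gamma_L$ as follows. Above $\Pi$ it is the arc with $x_0+e^{-L}B_1$ inserted. Below $\Pi$ it is the reversed mirror image of the arc with $x_0+e^{-L}B_0$ inserted. It has the given knot type. Its lower cone and cap are rotated copies of $C$ and $B_0$, because these are mirror symmetric.

The Gauss integrand is odd under reflections, so the part of $\gamma_L$ in the unit ball about $x_0$ has zero self-contribution to the writhe. Replacing $B_1$ by $B_0$ therefore changes the writhe by $O(e^{-L})$. It also makes the whole curve mirror symmetric. Hence
$$\operatorname{Wr}(\gamma_L)\to0\qquad(L\to\infty).\tag{3.3}$$

### 3.3. Proof of Theorem 1

We claim that if $\delta$ is small, depending only on the original $k$ points, then $\gamma_L$ has no zero modes for large $L$.

Suppose that $\psi_n$ is a zero mode for $L_n\to\infty$ and flux $2\pi\alpha_n$. The free operator has none, so we may assume $0<\alpha_n<1$ and $\alpha_n\to\alpha$. Choose a conformal metric in which $\mathbb S^3$ consists of a fixed outer piece, two fixed caps, and two necks $[-L_n,0]\times\mathbb S^2$.

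We use the connections $\mathrm d-i\varepsilon_n\mathrm d\Theta$ with $\varepsilon_n=1-\alpha_n$. Here the circle-valued function $\Theta$ equals $\arg F$ on the necks, is independent of $n$ on the other pieces, and differs from $\theta$ by a smooth function near the curve. Normalize $\psi_n$ so that its largest $L^2$-norm on a unit ball is $1$.

*Weak local limits vanish.* Around any sequence of base points, a subsequence of $\psi_n$ converges weakly to a solution $\psi$ with bounded local norms, by Lemma 5(a). It lives on the infinite cylinder, on a cap with an infinite end, or on the outer piece with two infinite ends. Each of these is mirror symmetric, since the reflection preserves the common holonomy of the meridians. To show that $\psi=0$ we may assume $R\psi=\pm\psi$.

On the cylinder, (2.4) shows that $\psi|_{\Pi_0}\in L^2$. The flux is now fixed, so the translates of $\psi$ are precompact in $L^2_{\rm loc}$ by Lemma 5(b). Any limit of translates going to infinity vanishes on $\Pi_0$, and hence everywhere. Thus the local norms of $\psi$ tend to zero at both ends. Using (2.4) again gives $\psi|_{\Pi_0}=0$, so $\psi=0$.

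On the other pieces, limits of translates along an end are bounded solutions on the cylinder, and so they vanish. The local norms again tend to zero, and (2.4) gives $\psi=0$.

If $\alpha<1$, the local convergence is strong by Lemma 5(b); for $\alpha=0$ apply it to $\alpha_n+1$. This contradicts the normalization. Hence $\varepsilon=\varepsilon_n\to0$.

*Reduction to amplitudes.* Apply Lemma 5(c) after localization. The remainders are precompact and tend weakly to zero, so they tend to zero. Therefore, on regions of bounded size, $\psi_n$ equals its singular term up to $o(1)$ in $L^2$, and its amplitude is parallel up to $o(1)$ in $L^2$. These errors are uniform in the position of the region, since the base points were arbitrary.

*The equation in a neck.* Define
$$y_j^+(t)=\sqrt{\frac{\varepsilon}{\pi\Omega(z_j^+)}}\int\frac{|F|^{\varepsilon}v}{z-z_j^+}\,\Omega\,\mathrm d^2z,\qquad y_j^-(t)=\sqrt{\frac{\varepsilon}{\pi\Omega(z_j^-)}}\int\frac{|F|^{-\varepsilon}u}{\overline{z-z_j^-}}\,\Omega\,\mathrm d^2z .$$
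By (3.2), $y_j^\pm=c_j^\pm+o(1)$ in $L^2$ on unit intervals, uniformly along the neck.

We differentiate in $t$ and use (3.1). The integrands become $\partial_{\bar z}$- and $\partial_z$-derivatives on the punctured plane, so only boundary terms remain. For $y_j^+$ there is none at infinity, where $u=O(1/|z|)$. There is none at the $z_l^+$, where $u/r\in L^2$ by Hardy's inequality. At $z_l^-$ only the singular term contributes, by the bound on the remainder in Lemma 5(c). The case of $y_j^-$ is symmetric. We obtain the exact identities
$$\dot y^+=\varepsilon Mc^-,\qquad \dot y^-=\varepsilon M^*c^+ .$$

Let $Y_n$ be the supremum of $|y^+|+|y^-|$ over both necks. Every arc of the outer piece or of a cap is attached to a neck, so the normalization forces $\liminf Y_n>0$.

Put $\xi_j=y_j^++\zeta_jy_j^-$ and $\eta_j=y_j^+-\zeta_jy_j^-$. Then
$$\dot\xi=\frac{2\varepsilon}\delta\,\xi+\varepsilon f,\qquad\dot\eta=-\frac{2\varepsilon}\delta\,\eta+\varepsilon g,\tag{3.4}$$
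where $f$ and $g$ have norm at most $CY_n+o(1)$ on unit intervals. Here and below $C$ depends only on the original $k$ points.

*Conclusion.* The caps are tuned, so $\eta(-L_n)=o(1)$. Integrating (3.4) forwards gives
$$\sup|\eta|\le C\delta Y_n+o(1).$$
Thus, up to this error, the amplitudes at the outer ends of the necks are related by parallel transport through the necks and caps. They are also related by parallel transport along the outer arcs, up to $o(1)$.

By (2.3) and (3.3), the transport once around $\gamma_{L_n}$ tends to $-1$. Hence all these amplitudes are at most $C\delta Y_n+o(1)$, and so is $\xi(0)$. Integrating (3.4) backwards gives the same bound for $\sup|\xi|$. Altogether
$$Y_n\le C\delta Y_n+o(1),$$
which is impossible for small $\delta$. Together with (3.3), this proves the theorem. ∎

## 4. Scattering operators and winding numbers

We now cut $\mathbb S^3$ along the boundaries of the tubes and compare boundary values of solutions. This follows the splitting approach to spectral flow of [Ni].

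### 4.1. Smooth connections

Let $X$ be a compact connected spin three-manifold with non-empty boundary and outer normal $\nu$, carrying a bundle with a unitary connection. Let $\psi^{\rm out}$ and $\psi^{\rm in}$ be the components of $\psi|_{\partial X}$ with $\sigma(\nu)=1$ and $\sigma(\nu)=-1$. Green's formula reads
$$\langle D\phi,\psi\rangle-\langle\phi,D\psi\rangle=i\langle\phi^{\rm out},\psi^{\rm out}\rangle-i\langle\phi^{\rm in},\psi^{\rm in}\rangle .\tag{4.1}$$

The conditions $\psi^{\rm in}=0$ and $\psi^{\rm out}=0$ are elliptic. They define mutually adjoint operators with domains in $H^1$ [BB]. Both are injective by (4.1) and unique continuation, and hence invertible. So the problem $D\psi=g$, $\psi^{\rm in}=f$ has a unique solution $\psi=G_Xg+P_Xf$.

By (4.1), $P_X$ is a multiple of the adjoint of $g\mapsto(G_X^*g)^{\rm in}$. It therefore extends to a compact operator between the $L^2$-spaces. Again by (4.1), the *scattering operator*
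$$U_Xf=(P_Xf)^{\rm out}$$
extends to a unitary. By the resolvent identity, $G_X$, $P_X$ and $U_X$ are norm continuous under bounded perturbations of $D$.

Let $\mathcal U$ be the group of unitaries of the form identity plus compact. The isomorphism $\operatorname{wind}:\pi_1(\mathcal U)\to\mathbb Z$ counts the eigenvalues crossing $-1$, with signs. It is additive under products and direct sums. We also apply it to paths $W_t$, $0\le t\le1$, with $W_1=e^{-i\Theta}W_0e^{i\Theta}$ for a circle-valued function $\Theta$. Such a path becomes a loop after conjugation by $e^{it\Theta}$, with $0\le\Theta<2\pi$.

**Lemma 7.** *Let a closed spin three-manifold $X\cup X'$ be split along a surface, and let $\widetilde E$ be a bundle with unitary connection on it. Then $-U_XU_{X'}\in\mathcal U$. For a smooth circle-valued $\Theta$ and the connections $\nabla+it\,\mathrm d\Theta$,*
$$\operatorname{wind}(-U_XU_{X'})=\pm\int_Sc_1(\widetilde E),$$
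*where $S$ is a regular level surface of $\Theta$.*

The proof is in the Appendix.

### 4.2. The tube around a field line

By Proposition 4 and Lemma 5(b), the construction above also applies to admissible spinors on the tube $N$ with the bundle $\mathcal L_p$. It gives operators $P_N(p)$ and $U_N(p)$.

We compare $N$ with the solid torus $V$ used in zero-surgery. It has coordinates $(r,\varphi,\theta)$, where now $(r,\varphi)$ are polar coordinates on a disc. Its metric agrees with that of $N$ on the collar $r\ge r_0/2$. The spin structure extends over $V$ because the longitude bounds a Seifert surface.

On $V$ take the smooth connection $\mathrm d+i\alpha\,\mathrm d\theta+i\beta\,\omega(r)\,\mathrm d\varphi$, where $\omega=1$ on the collar and $\omega=0$ near $r=0$. Its flux through a disc $\{\theta=\mathrm{const}\}$ is $2\pi\beta$. Put
$$Z(p)=U_V(p)^*U_N(p).$$

**Proposition 8.** *We have $Z(p)\in\mathcal U$. If $p_n\to p$, and either $p$ is not critical or $\alpha_n\ge\alpha$ for all $n$, then $U_N(p_n)\to U_N(p)$ in norm.*

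*Proof.* Let $\chi$ be supported in the collar and equal to $1$ near the boundary. Formula (4.1), applied to $P_Vf'$ and $\chi P_Nf$, gives
$$Z-1=iP_V^*[D,\chi]P_N .$$
So $Z-1$ is compact, and it suffices to prove that $P_N(p_n)\to P_N(p)$.

Suppose that $f_n\rightharpoonup f$ and that $\psi_n=P_N(p_n)f_n$ is bounded. Regarding $\chi\psi_n$ as a spinor on $V$, we have
$$\chi\psi_n=P_V(p_n)f_n+G_V(p_n)[D,\chi]\psi_n ,$$
so this sequence is precompact. The sequence $(1-\chi)\psi_n$ is precompact by Lemma 5. Indeed, case (c) occurs only if $p$ is not critical. Then $q_{p_n}^{-1}:H^{-1}\to L^2$ is uniformly bounded, so $c_n\to0$.

Every limit of $\psi_n$ is a solution with incoming data $f$, and hence equals $P_N(p)f$. If $\|P_N(p_n)\|$ were unbounded, this argument would produce a normalized solution with zero data, which is impossible. Hence $P_N(p_n)f_n\to P_N(p)f$ whenever $f_n\rightharpoonup f$. Since $P_N(p)$ is compact, this is norm convergence. ∎

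For $\beta\notin\frac12(1-\operatorname{Wr})+\mathbb Z$, let $w(\beta)$ be the winding number of $\alpha\mapsto Z(\alpha,\beta)$ over one period. It is locally constant. The next lemma corresponds to the analysis of loops around critical points in [PSS2].

**Lemma 9.** *The difference $w(\beta+1)-w(\beta)$ is a constant, equal to $\pm1$. Consequently $Z$ has winding number $\pm1$ around each critical point.*

*Proof.* The operator $U_V'(\alpha,\beta)=e^{i\varphi}U_V(\alpha,\beta+1)e^{-i\varphi}$ belongs to a filling of the same boundary bundle $\mathcal L_{(\alpha,\beta)}$, with one more unit of flux. Gauge invariance of $U_N$ gives
$$w(\beta+1)-w(\beta)=\operatorname{wind}\big((U_V')^*U_V\big).$$
The right side is defined and continuous for all real $\beta$, so we may compute it at $\beta=0$.

Let $X$ be the exterior of the knot, with an ordinary flux $2\pi\alpha$. By Lemma 7, $\operatorname{wind}(-U_XU_V)=0$ and $\operatorname{wind}(-U_XU_V')=\pm1$. This proves the first claim.

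For the second, take the boundary of a unit square centred at the critical point. The two sides on which $\alpha$ is constant give conjugate paths, and they cancel. ∎

### 4.3. Proof of Theorem 3

Let $X$ be the exterior of the tubes around $\gamma$. Write $U_N$, $U_V$ and $Z$ for the direct sums over all tubes and all summands $\mathcal L_p$. Then
$$W:=-U_XU_N=(-U_XU_V)\,Z\in\mathcal U .\tag{4.2}$$
Solutions on $X$ and on the tubes with equal boundary values glue to a solution on $\mathbb S^3$, by (4.1) and elliptic regularity. Therefore
$$\ker(W+1)\cong\ker\mathcal D_E .\tag{4.3}$$

By Lemma 9, $w$ vanishes on exactly one interval $(\beta_*,\beta_*+1)$ between consecutive critical values for $\gamma_1$. Near $\gamma_1$ write $E=\bigoplus_j\mathcal L_{(\alpha_j,\beta_j)}$, with the $\beta_j$ in this interval.

Since the linking numbers vanish, there is a circle-valued $\Theta$ on $X$ that equals $\theta$ near the first tube and is constant near the others. It extends over the solid tori $V$, and $E_t$ has the connection $\nabla+it\,\mathrm d\Theta$.

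The factor $Z$ in (4.2) is continuous in $t$, and its winding number is $\sum_jw(\beta_j)=0$. A regular level surface of $\Theta$ meets the support of the curvature only in one disc of the first solid torus. So Lemma 7 gives
$$\operatorname{wind}W=\pm\sum_j\beta_j ,$$
and the theorem follows from (4.3). ∎

We record a second consequence of (4.2).

**Corollary 10.** *Consider a continuous family of fluxes parametrized by a closed rectangle. Suppose that near $\gamma_1$ a summand $\mathcal L_p$ splits off continuously. Suppose also that along the boundary of the rectangle, $p$ avoids the critical set and winds once around exactly one critical point. If the scattering operators of all other summands and tubes are continuous on the rectangle, then some member of the family has a zero mode.*

*Proof.* In (4.2), all factors except $Z(p)$ extend continuously over the rectangle. By Lemma 9, $W$ has winding number $\pm1$ along the boundary. Now use (4.3). ∎

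## 5. Existence of zero modes for non-trivial links

### 5.1. Representations of link groups

We need two topological statements, both proved in the Appendix.

Kronheimer and Mrowka [KM1] showed that a non-trivial knot group has an $SU(2)$ representation sending the longitude to $-1$. The next proposition says that this value is crossed by a path of representations. Zentner [Ze] proved a related statement for the restrictions of representations to the boundary torus.

**Proposition 11.** *The group of a non-trivial knot has a continuous path of $SU(2)$ representations $\rho_x$, $0\le x\le1$, such that in a continuously varying orthonormal basis*
$$\rho_x(\mu)=\operatorname{diag}(e^{-2\pi ia},e^{2\pi ia}),\qquad\rho_x(\lambda)=\operatorname{diag}(e^{-2\pi ib},e^{2\pi ib}),\tag{5.1}$$
*with $0<a(x)<\frac12$, $0<b(x)<1$ and $b(0)<\frac12<b(1)$.*

**Lemma 12.** *Let $\gamma$ be a non-trivial link with vanishing linking numbers. After relabelling the components, there is a homomorphism from its group to the group of a non-trivial knot that sends $\mu_1$ and $\lambda_1$ to the meridian and the longitude.*

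### 5.2. Proof of Theorem 2

*Unlinks.* Take round circles in disjoint balls, each centred on a plane $\Pi$ and orthogonal to it. The link group is generated by loops in $\Pi$, so the reflection acts trivially on it. Every flux is therefore mirror symmetric, and Lemma 6 proves part 2.

For part 1 we may pass to a sublink, by giving the remaining components trivial holonomy. We may also raise the rank by adding a trivial summand.

*A non-zero linking number.* Suppose that $\gamma=\gamma_1\cup\gamma_2$ has linking number $l\neq0$. Put ordinary fluxes $2\pi t$ on $\gamma_1$ and $2\pi x$ on $\gamma_2$, with $|x|<1$. For $x<0$ we reverse $\gamma_2$, so that it carries the flux $2\pi|x|$. At $x=0$ the orientation plays no role.

By the one-sided statement in Proposition 8, the scattering operator of the second tube is continuous in $(t,x)$. Near $\gamma_1$ we have $p=(t,lx)$, which is critical at some point $(0,x_0)$ with $|x_0|\le\frac12$. Apply Corollary 10 to a small square around this point.

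*Vanishing linking numbers.* Pass to a minimal non-trivial sublink, with any orientation. Lemma 12 and Proposition 11 give representations $\rho_x$ of its group that satisfy (5.1) on $\gamma_1$.

Suppose first that $\operatorname{Wr}\gamma_1\notin2\mathbb Z$, and choose $x$ with $b(x)=\frac12$. Theorem 3 applies with $\beta_1=\beta_2\in\frac12+\mathbb Z$. The sum $\beta_1+\beta_2$ is odd, so there is a zero mode.

Suppose now that $\operatorname{Wr}\gamma_1\in2\mathbb Z$, so that $(0,\frac12)$ is critical. We claim that $\rho_x(\mu_j)\ne\pm1$ for $j\ne1$. Otherwise, multiplying by a sign character would give a representation of the group of the unlink $\gamma\setminus\gamma_j$. This does not change the image of $\lambda_1$. But $\lambda_1$ is trivial in that group, contradicting $0<b<1$.

So on the other tubes the eigenlines vary continuously and $\alpha\notin\mathbb Z$. Their scattering operators are continuous.

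Add the ordinary flux $2\pi(t-a(x))$ on $\gamma_1$, for $|t|\le t_0$. The two summands near $\gamma_1$ then have parameters
$$(t,\,b(x))\qquad\text{and}\qquad(t-2a(x),\,-b(x)).$$
For small $t_0$ the second is never critical. Along the boundary of the rectangle, the first winds once around $(0,\frac12)$ and around no other critical point. Corollary 10 completes the proof. ∎

## Appendix A

### A.1. Proof of Lemma 5

By (2.2), $\nabla u_n$ and $d^*v_n$ are bounded in $L^2$, and (a) follows. Away from $r=0$ we have compactness by elliptic regularity, so only concentration at $r=0$ has to be controlled. The diamagnetic and Sobolev inequalities in the normal discs give $\int_{r<\varrho}|u_n|^2\le C\varrho$.

Expand $v_n=\sum_mv_{n,m}(s,r)e^{im\theta}$. Put
$$\nu=m+\alpha_n,\qquad g_m=(\partial_r+\nu/r)v_{n,m},\qquad G_m(s)^2=\int|g_m|^2\,r\,\mathrm dr .$$
Then $\sum_m\int G_m^2\,\mathrm ds\le C$.

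Fix $0<\nu_0<1$. For $\nu\le\nu_0$, integration from $r_0$ gives
$$|v_{n,m}|\le\int_r^{r_0}(r'/r)^{\nu_0}|g_m|\,\mathrm dr'\le Cr^{-\nu_0}G_m .$$
For $\nu\ge\frac12$, integration from $0$ gives a coefficient $k_m(s)$ with
$$|v_{n,m}-k_m(s)r^{-\nu}|\le G_m/\sqrt{2\nu}.$$
Square integrability forces $k_m=0$ if $\nu\ge1$.

In case (b) we can choose $\nu_0$ so that no $\nu$ lies in $(\nu_0,1)$ for large $n$. Then $\int_{r<\varrho}|v_n|^2\le C\varrho^{2-2\nu_0}$, which proves (b).

In case (c) take $\nu_0=\frac12$. Only $m=0$ is exceptional, and we put $c_n=\sqrt{\pi/\varepsilon_n}\,k_0$. This gives the bound on $\phi_n$. The function $e_n$ concentrates at $0$, and $\|e_n\|_{L^2(\mathbb R^2)}\to1$. Hence $c_n$ is bounded and $(\phi_n)$ is precompact.

Finally, let $\eta\in H_0^1(I)$ have norm at most $1$. Pairing the second component of (2.1) with $\eta e_n$ gives
$$\langle(q_{p_n}\eta)e_n,v_n\rangle=\langle h^{1/2}d^*h^{1/2}\eta e_n,u_n\rangle .$$
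Since $d^*r^{-\alpha_n}=0$, the first entry on the right is bounded pointwise by $C|\eta|(\sqrt{\varepsilon_n}+|e_n|)$. As $u_n$ does not concentrate, the right side is $o(1)$. The left side is $\langle q_{p_n}\eta,c_n\rangle+o(1)$. Both errors are uniform in $\eta$, which proves the claim. ∎

### A.2. Proof of Lemma 7

The boundary values of solutions form the range of the Calderón projection. This is a pseudodifferential operator whose principal symbol is given by the half-space problem [Se, BW].

For a tangential momentum $\xi\in\mathbb C$, the decaying solutions on the two half-spaces satisfy $v=\mp i(\xi/|\xi|)u$. Thus $U_X^{-1}=-U_{X'}$ modulo compact operators, which is the first claim.

Let $W(t,e)=-U_XU_{X'}$ be defined using $D_t-e$, for $e\in\mathbb R$. Then $\ker(W(t,e)+1)\cong\ker(D_t-e)$. Differentiating the boundary value problem in $e$ and using (4.1) gives
$$-iU_X^*\,\partial_eU_X=P_X^*P_X>0,$$
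and likewise for $X'$. So when $e$ increases through an eigenvalue of $D_t$ of multiplicity $m$, exactly $m$ eigenvalues of $W$ cross $-1$, all anticlockwise.

Divide $[0,1]$ into intervals, on each of which some level $e$ is never an eigenvalue. Deform the path $e=0$ into the corresponding staircase. Only the steps in $e$ contribute to the winding number, and up to an overall sign they add up to the spectral flow of $D_t$.

By [APS, §7], this spectral flow equals, up to sign, the index on the mapping torus. That index is
$$\pm\int c_1(\widetilde E)\wedge\frac{\mathrm d\Theta}{2\pi}=\pm\int_Sc_1(\widetilde E).\qquad∎$$

### A.3. Proof of Proposition 11

Let $\Gamma$ be the knot group, and let $\mathcal R\subset\operatorname{Hom}(\Gamma,SU(2))$ be the set where $\rho(\lambda)=-1$. It is compact and real algebraic. So it has finitely many components $\mathcal R_i$, each invariant under conjugation.

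Since $\mu$ normally generates $\Gamma$, we have $\rho(\mu)\ne\pm1$ on $\mathcal R$. Hence (5.1) defines continuous functions $a\in(0,\frac12)$ and $b\in(0,1)$ near $\mathcal R$. Real algebraic sets are locally path connected. It therefore suffices to find an $i$ such that $b-\frac12$ takes both signs in every neighbourhood of $\mathcal R_i$.

Let $Y$ be the zero-surgery. Equip it with the $U(2)$ bundle whose determinant is dual to the core of the surgery torus, and trivialize the determinant away from this core. The critical points of the Chern–Simons functional CS then correspond to the conjugacy classes in $\mathcal R$.

Choose thickened loops $S^1\times D^2\to Y$, indexed by $0,\dots,l$, which share a base disc, avoid the core, and generate $\Gamma$. Let the zeroth be an embedded parallel copy of the core inside the surgery torus, so that it represents $\mu$. A smooth conjugation-invariant function $f$ on $SU(2)^{l+1}$ defines a holonomy perturbation $\Phi_f$, by averaging $f$ of the holonomies over $D^2$ ([Do, §5.5], [KM4, §3.2]). Its gradient is uniformly bounded in $L^\infty$. We use two known facts.

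1. The instanton homology of $Y$ with this bundle is non-zero, by [KM3, Theorem 7.21] and the irreducibility of $Y$ [Ga]. Hence $\mathrm{CS}+\varepsilon\Phi_f$ has a critical point for every small $\varepsilon$, since otherwise the chain complex would be zero.
2. Let $f=\operatorname{tr}g_0$. Then a critical point of $\mathrm{CS}+\varepsilon\Phi_f$ is projectively flat outside the zeroth solid torus. It defines a representation of $\Gamma$ with $b=\frac12+\kappa\varepsilon\sin2\pi a$, where $\kappa\neq0$ is a universal constant ([BD, Lemma 5], [KM2, §2]).

Suppose that no $i$ has the required property. Choose signs $s_i$ such that $\kappa s_i(b-\frac12)\le0$ near $\mathcal R_i$. Choose an invariant function $f$ that equals $s_i\operatorname{tr}g_0$ on a neighbourhood of $\mathcal R_i$ in $SU(2)^{l+1}$, for each $i$.

By fact 1 there are critical points $A_\varepsilon$, and their trace-free curvature is $O(\varepsilon)$. By Uhlenbeck compactness, a subsequence converges uniformly modulo gauge as $\varepsilon\to0^+$. The limit lies in some $\mathcal R_i$.

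For small $\varepsilon$, all holonomies of $A_\varepsilon$ then lie in the open set where $f=s_i\operatorname{tr}g_0$. Fact 2 gives representations tending to $\mathcal R_i$ with $\kappa s_i(b-\frac12)>0$. This is a contradiction. ∎

### A.4. Proof of Lemma 12

We use the following theorem of Wu [Wu, Theorem 1]. Let $\Sigma$ and $\Sigma'$ be distinct boundary tori of an orientable three-manifold. Suppose that $\Sigma$ is incompressible and that no incompressible annulus joins it to $\Sigma'$. If $\Sigma$ compresses in two Dehn fillings of $\Sigma'$, then their slopes have intersection number at most one.

We argue by induction on the number $K$ of components. The case $K=1$ is clear. If a proper sublink is non-trivial, we apply the induction hypothesis to it. So assume that all proper sublinks are trivial, and let $\Sigma_j$ be the boundary tori of the exterior.

The torus $\Sigma_1$ is incompressible. Otherwise $\gamma_1$ would bound a disc missing the other components, and $\gamma$ would be trivial.

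No incompressible annulus joins $\Sigma_1$ to $\Sigma_K$. Indeed, the longitudes are null-homologous in the exterior and the meridians are independent, so both boundary curves would be longitudes. Then $\gamma$ would arise from the unlink $\gamma\setminus\gamma_K$ by adding an untwisted parallel of $\gamma_1$, and it would be trivial.

The meridional filling of $\Sigma_K$ gives an unlink, so it compresses $\Sigma_1$. By Wu's theorem, the filling of slope $1/2$ does not. Since $\gamma_K$ is unknotted, this filling is the exterior of a link in $\mathbb S^3$ with $K-1$ components, and that link is non-trivial. It has the same meridians and longitudes, and its linking numbers vanish. The induction hypothesis applies to it. ∎
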